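\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}\newcommand{\UU}{\mathbb U}\newcommand{\HH}{\mathbb H}
\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}\newcommand{\cA}{\mathcal A}\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}\newcommand{\fU}{\mathfrak U}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}\newcommand{\sG}{\mathsf G}\newcommand{\sJ}{\mathsf J}
\newcommand{\sN}{\mathsf N}\newcommand{\sT}{\mathsf T}
\newcommand{\ri}{\mathrm i}\newcommand{\one}{\mathbf 1}\newcommand{\tL}{\widetilde L}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
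\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\age}{age}\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Quantum McKay correspondence for $\GL(2;\C)$]{Integral and higher-genus
quantum McKay correspondence for finite subgroups of $\GL(2;\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any finite subgroup of $\GL(2;\C)$ and $Y$ the minimal resolution of
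$\C^2/G$. We prove that, after analytic continuation, the $\C^\times$-equivariant
quantum connection of $[\C^2/G]$ splits into that of $Y$ and one rank-one summand
for each non-special representation of $G$. The inclusion of the first summand is
induced by the McKay functor through the $\widehat\Gamma$-integral structures, and
the ancestor potentials factorise accordingly in all genera. The theory of $Y$ is
recovered in a limit where the canonical coordinates of the non-special
representations tend to infinity. For $G<\SL(2;\C)$ this gives the integral and
all-genus Crepant Transformation Conjecture, which Brini and Ma proved for binary
dihedral groups.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Discrepant transformations and Gromov--Witten theory}
The Crepant Transformation Conjectures \cite{Ruan,BGr,CIT,Iri09} predict that
$K$-equivalent orbifolds have the same Gromov--Witten theory up to analytic
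continuation, and that the identification comes from an isomorphism of $K$-groups.
A birational transformation which lowers the canonical class should instead exhibit
one theory as a summand of the other. Iritani \cite{Iri20} conjectured that this
happens over a sector in the loop parameter $z$, compatibly with a semiorthogonal
decomposition of $K$-groups. For toric wall-crossings, Acosta--Shoemaker \cite{AS}
related the $I$-functions by asymptotic expansion, and \cite{Iri20} decomposed the
ancestor potentials and, formally in $z$, the quantum connections. The comparison
with $K$-theory is proved in \cite{Iri20} for weighted blow-ups of compact weak
Fano toric stacks. Cyclic surface singularities were studied by physical methods in
\cite{CLR}.

Surface quotients give a natural class containing both kinds of transformation. Let
$G<\GL(2;\C)$ be finite, $\cX=[\C^2/G]$, and $Y\to\C^2/G$ the minimal resolution.
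Then $\cX$ and $Y$ are $K$-equivalent exactly when $G<\SL(2;\C)$. In that case the
conjectures were proved in type A in \cite{CCIT,BCR}. In type D, Hu \cite{Hu} proved
the genus-zero statement of Bryan--Gholampour \cite{BGh}, and Brini--Ma \cite{BM}
proved its integral and higher-genus forms. Li--Perroni \cite{LP} identified the
rings at the orbifold point in all ADE types. For the remaining groups the classical
correspondence is due to Wunram \cite{Wun}. The exceptional curves of $Y$ account
only for the non-trivial \emph{special} representations of $G$, and $D^b(Y)$ is a
proper semiorthogonal summand of $D^b(\cX)$ \cite{IU,Kaw}.

\subsection{Main results}
We extend Theorems A and B of \cite{BM} from binary dihedral groups to all finite
subgroups of $\GL(2;\C)$, including those which contain reflections. As in
\cite{BM}, all theories are equivariant for the scalar action of $T=\C^\times$. The
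equivariant parameter is non-zero throughout, and we make no claim about the
non-equivariant limit.

Suppose that $G$ has $l+1$ special and $r$ non-special irreducible representations.
Let $\UU_K\colon K(Y)\to K(\cX)$ be the McKay embedding of equivariant $K$-groups,
and let $\UU(z)$ be the map which it induces on cohomology through the
$\widehat\Gamma$-classes. Put
\[
\fU_n\coloneqq\{u\in\C^n : |\Im(u_a-u_b)|<2\pi\ \text{for all }a,b\}.
\]

\begin{mainthm}[Integral quantum McKay correspondence, $=$Theorem~\ref{thm:A} and
Corollary~\ref{cor:SL}]
The big quantum cohomologies of $\cX$ and $Y$ converge. As functions of canonical
coordinates, indexed by all irreducible representations and by the special ones
respectively, they continue meromorphically to $\fU_{r+l+1}$ and $\fU_{l+1}$. Let
$\mathrm{pr}$ forget the non-special coordinates. Away from a proper analytic
subset, there is an isomorphism of connections
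\[
\Phi\colon\bigoplus_{\rho\ \mathrm{non\text{-}special}}
\Big(d+\frac{du_\rho}{z}\Big)\ \oplus\ \mathrm{pr}^*\nabla^Y
\ \xrightarrow{\ \sim\ }\ \nabla^{\cX}
\]
over $\Re z\geq0$, with an asymptotic expansion at $z=0$ which preserves the
pairings. It identifies the integral structures, and induces $\UU_K$ on that of $Y$.
If $G<\SL(2;\C)$, then $\Phi$ is constant and $\UU$ is a symplectic isomorphism
identifying the Lagrangian cones.
\end{mainthm}

\begin{mainthm}[Higher-genus quantum McKay correspondence, $=$Theorem~\ref{thm:B}]
Under the same continuation, the total ancestor potentials satisfy
$\cA_{\cX}=\widehat\Phi\,(\cA_{\rm pt}^{\otimes r}\otimes\cA_Y)$ up to a scalar
factor. If $G<\SL(2;\C)$, then $\widehat\UU$ identifies the total descendent
potentials up to a scalar factor.
\end{mainthm}

When $r>0$ the map $\Phi$ depends on $z$. Our last result shows that this dependence
disappears at infinity, so that the theory of $Y$ can be read off from that of
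$\cX$.

\begin{mainthm}[Decoupling limit, $=$Theorem~\ref{thm:C}]
Fix generic values of the special canonical coordinates, and let the others tend to
infinity along a generic ray in a suitable open cone. In normalised idempotent
frames, the unit of $\cX$ tends to the unit of $Y$. The $R$-matrix of $\cX$ tends to
the direct sum of the $R$-matrices of $Y$ and of $r$ points or affine lines. Only
points occur if $G$ contains no reflections.
\end{mainthm}

The proof in \cite{BM} evaluates the periods of a mirror curve. We use no mirror and
no classification of the groups. Instead we show that each theory solves a
Riemann--Hilbert problem whose jump is the Hilbert series of a tilting algebra: the
skew group algebra for $\cX$, and the reconstruction algebra for $Y$. The second
series is a principal submatrix of the first, and this gives Theorem~A. The
description of semisimple Frobenius manifolds by such problems is Dubrovin's
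\cite{Dub}, and its use for discrepant transformations was proposed in \cite{Iri20}.
Our identification of the jumps is an equivariant form of Gamma conjecture~II
\cite{GGI}; see \cite{CV} for projective spaces. Most of the work concerns $Y$,
which is in general neither toric nor weak Fano. There we combine Givental's pole
recursion \cite{Giv96} with shift operators \cite{Iri17}. For Theorem~B we compare
$R$-calibrations, following \cite{BCR,BM}. Theorem~C rests on a filtration of the
non-special part of $D^b(\cX)$ and on a vanishing lemma for a limiting
Riemann--Hilbert problem.

\subsection{Organisation}
Section~\ref{sec:prelim} fixes conventions and states the results we quote.
Section~\ref{sec:RH} attaches a Riemann--Hilbert problem to a basis of the
$K$-group, and Section~\ref{sec:asym} identifies its solutions with the quantum
cohomologies of $\cX$ and $Y$. Theorems A, B and C are proved in
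Sections~\ref{sec:A}, \ref{sec:B} and~\ref{sec:C}. Appendix~\ref{app} contains a
gluing lemma used throughout.

\section{Preliminaries}\label{sec:prelim}

\subsection{Special McKay correspondence}
Write $V=\C^2$, and let $\cZ$ be $\cX$ or $Y$. Let $K(\cZ)$ and $K^c(\cZ)$ be the
Grothendieck groups of $T$-equivariant coherent sheaves with arbitrary and with
compact support. They are modules over $\Z[q^{\pm1}]$, where $q$ is the character of
weight one, and a bar denotes $q\mapsto q^{-1}$. The Euler form $\chi$ is antilinear
in its first argument. Its values are rational functions of $q$, and Laurent
polynomials if one argument is in $K^c$.

For a representation $\rho$ put $M_\rho=(\C[V]\otimes\rho)^G$. Let $E_1,\dots,E_l$
be the exceptional curves of $Y$.

\begin{thm}[\cite{Wun,VdB,Wem}]\label{thm:wunram}
There are irreducible representations $\rho_0=1,\rho_1,\dots,\rho_l$, trivial on the
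reflections in $G$, with the following properties. The pull-back $\cM_i$ of
$M_{\rho_i}$ to $Y$, modulo torsion, is a globally generated vector bundle with
$c_1(\cM_i)\cdot E_j=\delta_{ij}$. The sum $\bigoplus\cM_i$ is a tilting bundle. Its
endomorphism algebra is $\End(\bigoplus M_{\rho_i})$ and has global dimension at
most three.
\end{thm}

These are the special representations. The theorem is usually stated for groups
without reflections. In general one applies it to $G/G'$ acting on $V/G'\cong\C^2$,
where $G'$ is generated by the reflections. Away from the origin $\cO\otimes\rho_i$
is pulled back from $V/G$, so that
\begin{equation}\label{eq:homs}
\Hom_{\cX}(\cO\otimes\rho_i,\cO\otimes\rho)=\Hom(M_{\rho_i},M_\rho).
\end{equation}
Hence $\cM_i\mapsto\cO\otimes\rho_i$ extends to a fully faithful functor preserving
compact supports. This is the McKay functor of \cite[Prop.~1.1]{IU}, and $\UU_K$ is
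the isometric embedding which it induces.

The classes $\cO\otimes\rho$ and $\cM_i$ are bases of $K(\cX)$ and $K(Y)$. We call
the dual bases of $K^c(\cX)$ and $K^c(Y)$ \emph{standard}. The first consists of the
skyscrapers $\cO_0\otimes\rho$. In the second, the class dual to $\cM_i$ for
$i\geq1$ is $\cO_{E_i}(-1)$, up to a unit $\pm q^k$.

\subsection{Gromov--Witten invariants}
By homogeneity we may set the equivariant parameter $\nu$ equal to $1$. Let $H_\cZ$
be the resulting equivariant Chen--Ruan cohomology. A star denotes the adjoint for
its Poincar\'e pairing and for the standard bilinear form on $\C^N$. We put
$\hbar\coloneqq1/z$.

The quantum connection $\nabla^\cZ=d+\hbar\,d\tau\star_\tau$ has the usual
descendent fundamental solution $L_\cZ(\tau,\hbar)$, with
\[
L_\cZ|_{\hbar=0}=1,\qquad L_\cZ\one=\one-\hbar\tau+O(\hbar^2),\qquad
L_\cZ(-\hbar)^*L_\cZ(\hbar)=1 .
\]
The Lagrangian cone is $\cL_\cZ=\bigcup_\tau zL_\cZ^{-1}H_\cZ[z]$. Our $z$ is the
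negative of Givental's, and quantisations are taken after this change of sign. For
$\cX$ we have $L_\cX(0,\hbar)=1$. For $Y$ we identify $H_Y$ with $H^2_T(Y)$ and put
$Q_i(\tau)=\exp\int_{E_i}\tau$. Then
\begin{equation}\label{eq:LY}
L_Y=\tL_Y(Q(\tau),\hbar)\,e^{-\tau\hbar},\qquad
\tL_Y\alpha=\alpha-\sum_{\beta\neq0}Q^\beta\,
\mathrm{ev}_{1*}\Big(\frac{\mathrm{ev}_2^*\alpha}{z+\psi_2}
\cap[\overline M_{0,2}(Y,\beta)]^{\rm vir}\Big).
\end{equation}
At this stage these are formal series, whose coefficients are rational in $\hbar$.

\subsection{Integral structures}
For an equivariant Chern root $\delta$ on which the stabiliser acts by
$e^{2\pi\ri f}$, $0\leq f<1$, set
\[
\gamma_f(\delta;\hbar)=(2\pi\hbar)^{-1/2}\,\hbar^{f-\delta\hbar}\,
\Gamma(1-f+\delta\hbar),\qquad\gamma\coloneqq\gamma_0 .
\]
Iritani's framing \cite{Iri09} is
\[
\Psi_\cZ(\cE)=\prod_\delta\gamma_f(\delta;\hbar)\cdot\ch_\hbar(\cE),\qquad
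\ch_\hbar=(2\pi\ri\hbar)^{\deg_0/2}\,\mathrm{inv}^*\ch ,
\]
where $\delta$ runs over the roots of $T\cZ$, $\deg_0$ is the unshifted equivariant
degree, and $\mathrm{inv}$ is the involution of the inertia stack. Under $\Psi_\cZ$
the character $q$ acts as $e^{2\pi\ri\hbar}$, and we identify the two. The flat
sections $L_\cZ\Psi_\cZ(\cE)$ form the \emph{integral structure}, and
\[
\UU\coloneqq\Psi_\cX\,\UU_K\,\Psi_Y^{-1}\colon H_Y\to H_\cX .
\]
The reflection formula gives, for $0<f<1$,
\begin{equation}\label{eq:refl}
\gamma(\delta;e^{-\pi\ri}\hbar)\gamma(\delta;\hbar)
=\frac{\delta}{1-e^{2\pi\ri\delta\hbar}},\qquad
\gamma_{1-f}(\delta;e^{-\pi\ri}\hbar)\gamma_f(\delta;\hbar)
=\frac1{1-e^{2\pi\ri(\delta\hbar-f)}} .
\end{equation}
By localisation and Serre duality it follows that
\begin{equation}\label{eq:pairing}
\big(\Psi_\cZ(\cE)(e^{-\pi\ri}\hbar),\Psi_\cZ(\cE')(\hbar)\big)
=\overline{\chi(\cE',\cE)} .
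\end{equation}

\subsection{Quantisation}\label{sec:quant}
Near a semisimple point let $u_1,\dots,u_N$ be canonical coordinates and
$U=\diag(u_a)$. An \emph{$R$-calibration} is a series
$R=R_0+R_1z+\cdots\in\Hom(\C^N,H_\cZ)[\![z]\!]$ such that $Re^{-U\hbar}$ is flat and
$R(-z)^*R(z)=1$. The columns of $R_0$ are the normalised idempotents, and we call
$R_0^{-1}R$ the $R$-matrix. Two calibrations with the same $R_0$ differ by a right
factor $\exp\sum_ka_kz^{2k-1}$, with $a_k$ constant and diagonal.

By the Givental--Teleman theorem \cite{Giv01,Tel}, exactly one calibration, the
\emph{canonical} one, produces the Gromov--Witten cohomological field theory. The
total ancestor potential is then
\begin{equation}\label{eq:GT}
\cA_\cZ\propto\widehat R\,\cA_{\rm pt}^{\otimes N}.
\end{equation}
This also holds over the algebraic closure of a field of formal series \cite{CI}.
Potentials are functions of the dilaton-shifted descendent variables. Their
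correlators are rational in the variables of the first descendent level, so they can
be re-expanded about a different dilaton shift, as in \cite{CI} and
\cite[Thm.~1.2]{Iri20}. The total descendent potential is
$\mathsf Z_\cZ\propto\widehat{L_\cZ^{-1}}\cA_\cZ$.

\section{Riemann--Hilbert problems from $K$-theory}\label{sec:RH}

\subsection{Exceptional bases}
Call a matrix of series in real powers of $q$ \emph{positive} if only positive
exponents occur. Rational functions are expanded at $q=0$. For a matrix $\sC$ and
$h\in\R^N$, put $\sC^\dagger=\overline{\sC}{}^{\,T}$ and
$(\sC^h)_{ab}=q^{h_b-h_a}\sC_{ab}$. We write $e_{ab}$ for the elementary matrices.

\begin{defn}
Let $S=(S_a)$ be a basis of $K^c(\cZ)$, with Gram matrix
$\sC=(\chi(S_a,S_b))$. Heights $h\in\R^N$ are \emph{admissible} if $\sC^h-1$ is
positive, and $S$ is \emph{exceptional} if it has admissible heights. Its
\emph{chamber} is the convex open set
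\[
\fU(S)=\{u\in\C^N:\Im u/2\pi\text{ is admissible}\}.
\]
Suppose that $\sC^h-1-c\,e_{ab}$ is positive for some $h$, some $a\neq b$ and some
$c\in\Z$, and that $k=h_a-h_b$ is an integer. A \emph{mutation} replaces $S_a$ by
$S_a-cq^{-k}S_b$, or $S_b$ by $S_b-cq^kS_a$. Bases related by mutations, reorderings
and multiplications by $\pm q^{j}$ are \emph{equivalent}.
\end{defn}

After either mutation, $\sC^h-1+c\,e_{ba}$ is positive. So the old basis is
exceptional on one side of the wall $h_a-h_b=k$, and the new one on the other side.
The two kinds of mutation are inverse to each other.

The standard bases are exceptional with $h=0$. Indeed $\sC^{-1}$ is the matrix
Hilbert series of a non-negatively graded algebra whose degree-zero part is $\C^N$.
Their chambers therefore contain $\fU_N$.

Divide an exceptional basis into consecutive blocks, and let $\sC=\sC_-\sC_0\sC_+$
be the block Gauss decomposition into lower unitriangular, diagonal and upper
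unitriangular factors. Gaussian elimination shows that
\begin{equation}\label{eq:gauss}
h\text{ is admissible}\quad\Longrightarrow\quad
\sC_-^h-1,\quad\sC_0^h-1,\quad\sC_+^h-1\quad\text{are positive}.
\end{equation}

\begin{lem}\label{lem:flag}
Let $\sB$ be block upper unitriangular over $\Z[q^{\pm1}]$. If $S$ and $S\sB$ are
both exceptional, then they are equivalent.
\end{lem}
\begin{proof}
The Gauss factors of $S\sB$ are $\sB^\dagger\sC_-$, $\sC_0$ and $\sC_+\sB$. Hence
admissible heights for both bases lie in the convex open set where $\sC_0^h-1$ is
positive. Join generic such heights by a path in this set which crosses the walls
$h_a-h_b\in\Z$ one at a time.

Follow the path, starting with $S$. When the heights cease to be admissible for the
current basis, its normalised Gram matrix is $1+c\,e_{ab}$ plus a positive matrix,
with $c\neq0$. The indices $a,b$ lie in different blocks, since otherwise $\sC_0^h$
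would have the same constant term. Mutate the element in the later block. This is a
block upper unitriangular change, so it preserves $\sC_0$, and we can continue.

We are reduced to the case where $S$ and $S\sB$ have a common admissible $h$. By
\eqref{eq:gauss}, both $\sB^h-1$ and $(\sB^h)^\dagger-1$ are then positive, so
$\sB=1$.
\end{proof}

\subsection{Analytic continuation}
Put $\HH_+=\{|\arg\hbar|\leq\pi/2\}$ and $\HH_-=\{|\arg\hbar+\pi|\leq\pi/2\}$. For
$\hbar\in\HH_\pm$, the symbol $-\hbar$ means $e^{\mp\pi\ri}\hbar$. Let $S$ be
exceptional, and let $(P_a)$ be the basis of $K(\cZ)$ with
$\chi(P_a,S_b)=\delta_{ab}$. Let $\Psi_+$ be the matrix with columns $\Psi_\cZ(P_a)$
on $\HH_+$, and $\Psi_-$ the matrix with columns $\Psi_\cZ(S_a)$ on $\HH_-$. By
\eqref{eq:pairing},
\begin{equation}\label{eq:jumps}
\Psi_-(-\hbar)^*\Psi_+(\hbar)=1,\qquad
\Psi_-=\Psi_+\sC\ \text{ on }\ri\R_{>0},\qquad
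\Psi_-=\Psi_+\sC^\dagger\ \text{ on }\ri\R_{<0}.
\end{equation}
In particular $\Psi_\pm$ are holomorphic and invertible off a discrete subset of
$\R$.

\begin{defn}
For $u\in\fU(S)$, a solution of $\mathrm{RH}(S,u)$ is a meromorphic function
$L\colon\C\to\End H_\cZ$, holomorphic at $0$ with $L(0)=1$, such that
\[
R_\pm\coloneqq L\,\Psi_\pm\,e^{U\hbar}
\]
is holomorphic on $\HH_\pm$ and bounded there as $\hbar\to\infty$.
\end{defn}

\begin{prop}\label{prop:RH}
\begin{enumerate}
\item A solution is unique and satisfies $L(\hbar)L(-\hbar)^*=1$. The matrices
$R_\pm$ are invertible, and have a common asymptotic expansion $R(z)$ with
$R(-z)^*R(z)=1$.
\item If $\mathrm{RH}(S,u)$ is solvable for one $u$, it is solvable off a proper
analytic subset of $\fU(S)$. Both $L$ and $R$ are then meromorphic in $u$, and
\begin{equation}\label{eq:flat}
dL=-\hbar\,R_0\,dU\,R_0^{-1}L,\qquad dR=\hbar\,(R\,dU-R_0\,dU\,R_0^{-1}R).
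\end{equation}
\item In that case the same holds for every equivalent basis. Its solution $(L,R)$
is a meromorphic continuation of the given one, up to the order and signs of the
columns of $R$ and translations of the $u_a$ by $2\pi\ri\Z$.
\end{enumerate}
\end{prop}
\begin{proof}
For two solutions, $L(\hbar)L'(-\hbar)^*=R_\pm(\hbar)R'_\mp(-\hbar)^*$ is entire,
bounded and equal to $1$ at the origin. This gives unitarity, uniqueness and
invertibility.

Let $\cV$ be the sheaf of meromorphic covectors $f$ which are holomorphic at $0$ and
for which $f\Psi_\pm$ is holomorphic on $\HH_\pm$. It is a vector bundle on $\C$ and
does not depend on $S$. The rows of $\Theta_\pm=(\Psi_\pm e^{U\hbar})^{-1}$ are
frames of $\cV$ on slightly larger sectors. By \eqref{eq:jumps} and admissibility,
their transition matrices are exponentially close to $1$. Lemma~\ref{lem:glue}
extends $\cV$ to a holomorphic family $\cV_u$ of bundles on $\PP^1$. A solution is
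the same as a global frame of $\cV_u$ normalised at $0$. This proves the rest of (1)
and the meromorphy in (2). The matrix
$dL\,L^{-1}=dR_\pm R_\pm^{-1}-\hbar R_\pm dU\,R_\pm^{-1}$ is entire, is $O(\hbar)$ at
infinity and vanishes at $0$. This gives \eqref{eq:flat}.

For (3) it is enough to treat the mutation $S_a'=S_a-cS_b$ at a wall $h_a=h_b$. Then
$\Psi'_-=\Psi_-(1-c\,e_{ba})$ and $\Psi'_+=\Psi_+(1+c\,e_{ab})$. Let $u$ vary near a
point of the wall with $\Re(u_a-u_b)>0$. Use the frames
$\Theta'_+,\Theta_-,\Theta'_-,\Theta_+$ on the first, second, third and fourth
quadrants. Along the imaginary axis the transitions come from $(1-c\,e_{ab})\sC$ and
$\sC^\dagger(1-c\,e_{ba})$, in which the off-diagonal constant term has cancelled.
Along the positive and negative real axes they are
\[
1+c\,e^{-(u_a-u_b)\hbar}e_{ab}\qquad\text{and}\qquad
1-c\,e^{(u_a-u_b)\hbar}e_{ba}.
\]
All four are exponentially close to $1$, so we obtain a holomorphic family of
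bundles across the wall. If $\Im(u_a-u_b)<0$, the two exponentials decay throughout
the first and third quadrants respectively, and the family is that of $S$. If
$\Im(u_a-u_b)>0$, they decay throughout the fourth and second quadrants, and the
family is that of $S'$. These changes of frame do not affect asymptotic expansions.
\end{proof}

\begin{defn}
An exceptional basis $S$ is \emph{asymptotic} if $L_\cZ$ converges and the solution
of $\mathrm{RH}(S,u)$ is an analytic continuation of $L_\cZ(\tau)$, where
$\tau=-\partial_\hbar L|_{\hbar=0}\one$.
\end{defn}

In this case \eqref{eq:flat} shows that the $u_a$ are canonical coordinates and that
$R$ is an $R$-calibration. By Proposition~\ref{prop:RH}(3), a basis equivalent to an
asymptotic one is asymptotic.

\section{Asymptotic bases}\label{sec:asym}

\begin{thm}\label{thm:asym}
The standard bases of $K^c(\cX)$ and $K^c(Y)$ are asymptotic.
\end{thm}

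We treat $\cX$ in Proposition~\ref{prop:X}, and $Y$ in Lemma~\ref{lem:BB} and
Proposition~\ref{prop:Y}.

\subsection{The orbifold end}

\begin{prop}\label{prop:X}
The standard basis of $K^c(\cX)$ is asymptotic, and its series $R$ is the canonical
calibration.
\end{prop}
\begin{proof}
Let $g$ have eigenvalues $e^{2\pi\ri f_j(g)}$, $j=1,2$. The vector
$\Psi_\cX(\cO\otimes\rho)$ is holomorphic on $\HH_+$. By Stirling's formula,
\begin{equation}\label{eq:RX}
\Psi_\cX(\cO\otimes\rho)\,e^{2\hbar}\sim
\sum_{(g)}\exp\Big(\sum_{j=1}^2\sum_{k\geq1}
\frac{B_{k+1}(f_j(g))}{k(k+1)}z^k\Big)\chi_\rho(g^{-1})\one_g .
\end{equation}
The Gamma function has no zeros and the character table is invertible. So
$\Psi_+e^{2\hbar}$ has a holomorphic inverse on $\HH_+$, bounded at infinity. By
\eqref{eq:jumps}, $\Psi_-e^{2\hbar}$ is holomorphic on $\HH_-$ and bounded at
infinity. Hence $L=1$ solves the problem at $u=(2,\dots,2)$, and the solution is
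holomorphic nearby.

At $\tau=0$ the vectors $\sum_{(g)}\chi_\rho(g^{-1})\one_g$ are the normalised
idempotents \cite{JK}. By orbifold quantum Riemann--Roch \cite{Tse}, the right-hand
side of \eqref{eq:RX} is the canonical calibration at that point; compare
\cite[Lem.~6.5]{BCR}. Normalise the canonical coordinates to equal $2$ at $\tau=0$.
The second equation in \eqref{eq:flat} expresses every derivative of $R$ in terms of
$R$. So our series and the canonical calibration have the same Taylor expansion in
$u$. By the first equation, the same holds for $L$ and $L_\cX$.
\end{proof}

\subsection{The resolution end}
Every point of $Y$ has a limit under $T$ at $0$, and only points of the exceptional
locus or fixed points have one at $\infty$. So exactly one fixed component $F_0$ has
all its normal weights positive. It is a point or one of the $E_i$. Every other
fixed component is a point with one positive and one negative weight.

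A non-fixed curve $E_i$ has a lower end $p$ and an upper end $p'$, with tangent
weights $w=w_i>0$ and $-w$. This partially orders the fixed components. Taking upper
ends is a bijection from the non-fixed curves to the fixed points outside $F_0$. If
$E_i^2=-s$ and the normal weight at $p$ is $v$, then the normal weight at $p'$ is
$v'=v+sw$. Since $s\geq2$, induction from $F_0$ shows that the two weights at any
fixed point have positive sum. Their greatest common divisor is the order $m$ of the
kernel of the action.

We identify $H_Y$ with $\bigoplus_FH^*(F)$, and write $t^{\rm s}=(t_F)_F$ for the
degree-zero part of $t\in H_Y$. Thus $e^{t_p-t_{p'}}=Q_i(t)^{w}$.

\begin{lem}\label{lem:BB}
The classes $\cO_{E_i}(-1)$, $1\leq i\leq l$, and $\cO_{F_0}$ form an exceptional
basis $S^{\rm LR}$ of $K^c(Y)$, equivalent to the standard one. If $F_0$ is a curve,
the height of $\cO_{F_0}$ may exceed that of $\cO_{F_0}(-1)$ by any sufficiently
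small positive amount.
\end{lem}
\begin{proof}
Since $\chi(\cO_Y,\cO_{F_0})=1$, this basis differs from the standard one by units
and by adding multiples of the $S_i\coloneqq\cO_{E_i}(-1)$ to the remaining element.
By Lemma~\ref{lem:flag} it suffices to find admissible heights.

For a non-fixed curve, $\chi(S_i,S_i)=1+\sum_{k=1}^{s-1}q^{v+kw}$. If $E_i$ and
$E_j$ meet, then $\chi(S_i,S_j)=-q^\alpha$ and $\chi(S_j,S_i)=-q^{\alpha'}$, where
$\alpha+\alpha'>0$ is the sum of the weights at the intersection. The dual graph is
a tree, so we may choose the differences $h_i-h_j$ along its edges independently to
make both normalised exponents positive.

If $F_0$ is a curve of self-intersection $-s$, then
\[
\chi(\cO_{F_0}(a),\cO_{F_0}(b))=(b-a+1)-(b-a+1-s)q^m ,
\]
and $\cO_{F_0}$ pairs with the other $S_j$ as $\cO_{F_0}(-1)$ does. So we may give
it a slightly larger height.

If $F_0=\{p\}$, normalise the $S_i$ through $p$ to have weight zero there. We may
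give them equal heights, because $\alpha,\alpha'$ are then the weights at $p$. We
have $\chi(S_i,\cO_p)=1-q^v$, $\chi(\cO_p,S_i)=-q^w(1-q^v)$ and
$\chi(\cO_p,\cO_p)=(1-q^v)(1-q^w)$. Again a slightly larger height for $\cO_p$ is
admissible.
\end{proof}

The next lemma shows that the poles of the Gamma class cancel those of the
fundamental solution.

\begin{lem}\label{lem:poles}
Let $\hbar_0>0$ and $\cE\in K(Y)$. Regard
$\tL_Y(Q)\,e^{(\tau_{F_0}-\tau^{\rm s})\hbar_0}\,\Psi_Y(\cE)$ as a series in real
powers of $Q=Q(\tau)$. Each of its coefficients is holomorphic at $\hbar=\hbar_0$.
\end{lem}
\begin{proof}
Suppose first that $m\hbar_0\in\Z$. Then $\hbar_0$ is a cocharacter of $T/\mu_m$,
semi-negative in the sense of \cite{Iri17}. We may assume that $\cE$ is
$T/\mu_m$-equivariant, as such classes generate $K(Y)$ over $\Z[q^{\pm1}]$. Restore
the parameter $\nu$. By \cite[Def.~3.13 and Thm.~3.14]{Iri17} we have
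$\tL_Y\,\mathcal S=\mathbb S\,\tL_Y$, where both operators begin with the
substitution $\nu\mapsto\nu-\hbar_0z$. In $\mathbb S$ it is followed by a matrix
whose $Q$-coefficients are polynomial in $\nu$ and $z$. In $\mathcal S$ it is
followed, on each $F$, by multiplication by
\[
e^{(\tau_{F_0}-\tau_F)\hbar_0}\prod_\delta
z^{n_\delta}\frac{\Gamma(1+\delta/z)}{\Gamma(1+\delta/z-n_\delta)} .
\]
Here $\delta$ runs over the normal roots and $n_\delta$ is $\hbar_0$ times the
weight of $\delta$. The product undoes the substitution in $\Psi_Y(\cE)$. Our series
is therefore $\mathbb S\big(\tL_Y\Psi_Y(\cE)\big)$. The evaluation maps are proper,
so $\tL_Y\Psi_Y(\cE)$ is regular at $\nu=0$ in a $\C[\nu]$-basis of $H_T^*(Y)$. The
claim follows.

Now let $m\hbar_0\notin\Z$ and put $z_0=1/\hbar_0$. At any fixed point, at most one
of the two weights becomes an integer on multiplication by $\hbar_0$. Poles of
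$\tL_Y$ or $\Psi_Y(\cE)$ at $\hbar_0$ arise only from the non-fixed curves $E_i$
with $d\coloneqq w\hbar_0\in\Z$. These curves are disjoint, their ends $p,p'$ are
isolated fixed points, and $v\hbar_0,v'\hbar_0\notin\Z$. For each of them, the
singular terms are the column $\tL_Y\one_p$ and the component $\Psi_Y(\cE)_{p'}$.

In the localisation formula for \eqref{eq:LY}, the pole of $\tL_Y\one_p$ comes from
maps whose second marking lies over $p$ on a $d$-fold cover of $E_i$. The node over
$p'$, if there is one, has non-zero smoothing weight because $v'\hbar_0\notin\Z$. So
Givental's recursion \cite{Giv96} applies, and the rest of the curve contributes
$-wv'\,\tL_Y|_{z=z_0}\one_{p'}$. The cover has $d$ automorphisms, moving deformation
weights $\pm kz_0$ for $1\leq k\leq d$, and obstruction weights $v+kz_0$ for
$0<k<sd$. Hence
\[
\operatorname*{Res}_{z=z_0}\tL_Y\one_p=C\,Q_i^d\,\tL_Y|_{z=z_0}\one_{p'},\qquad
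C=\frac{(-1)^dz_0^{1-2d}}{(d!)^2}\prod_{k=1}^{sd}(v+kz_0).
\]
On the other hand $\Gamma(1-w\hbar)$ has residue $(-1)^{d-1}z_0/d!$ at $z=z_0$, so
\[
\operatorname*{Res}_{z=z_0}
\frac{\gamma(-w;\hbar)\gamma(v';\hbar)}{\gamma(w;\hbar)\gamma(v;\hbar)}=-C .
\]
Finally $e^{(\tau_p-\tau_{p'})\hbar_0}=Q_i^d$, and
$\ch_\hbar(\cE)_p=\ch_\hbar(\cE)_{p'}$ when $q^w=1$. The two residues cancel.
\end{proof}

We now introduce a model for the large radius limit. For a normal root $\delta$ of
$F$, write $\delta>0$ or $\delta<0$ according to the sign of its weight, and put
\[
\sG_+=\prod_{\delta>0}\gamma(\delta;\hbar)
\prod_{\delta<0}\frac{\delta}{\gamma(\delta;-\hbar)},\qquad
\sG_-=\prod_{\delta>0}\frac{\delta}{\gamma(\delta;-\hbar)}
\prod_{\delta<0}\gamma(\delta;\hbar).
\]
These operators on $H_Y$ are holomorphic and invertible on $\HH_+$ and $\HH_-$
respectively. Let $\kappa=\sum_\delta(\delta-\delta\log\delta)\in H_Y$ and
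$\sD_\pm=e^{\kappa\hbar}\sG_\pm$. For suitable determinations of logarithms and
square roots, both $\sD_\pm$ have the Stirling expansion
\[
\sD=\prod_\delta\delta^{1/2}\exp\Big(\sum_{k\geq1}\frac{B_{2k}}{2k(2k-1)}
\Big(\frac z\delta\Big)^{2k-1}\Big).
\]
By \eqref{eq:refl}, $\sD_+\sD_-^{-1}=1+O(e^{-|\hbar|})$ near the imaginary axis.

Let $L_\circ$ be the direct sum of the non-equivariant fundamental solutions of the
fixed components, and write $L_\circ(t+\kappa)=\tL_\circ\,e^{-(t+\kappa)\hbar}$. The
matrix $\tL_\circ$ is the identity unless $F_0\cong\PP^1$, in which case it has one
block of Bessel series. It is holomorphic in $Q=Q(t)$ and equals $1$ at $Q=0$. For
large $\hbar$, both it and its inverse are $O(|\hbar|^Ce^{C|Q|^{1/2}|\hbar|})$.

\begin{prop}\label{prop:Y}
The basis $S^{\rm LR}$ is asymptotic. Near the large radius limit its series is
$R=M(Q,z)\,R_\circ$, where $R_\circ$ is the canonical calibration of the fixed locus
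at $t+\kappa$. The coefficients of $M\in\End(H_Y)[\![z]\!]$ are holomorphic at
$Q=0$, and $M(0,z)=\sD$.
\end{prop}
\begin{proof}
Normalise $\cO_{E_i}(-1)$ to have weight zero at its upper end when $E_i$ is not
fixed. In localised $K$-theory each element of $S^{\rm LR}$ is a sum of classes
supported on fixed components. Keeping only the highest component gives a basis
$S^\circ$ with $S^{\rm LR}=S^\circ\sB$. Here $\sB(q)$ is block unitriangular for the
partial order, and its poles in $\C^\times$ are roots of unity. By \eqref{eq:refl},
\begin{equation}\label{eq:triang}
\Psi_-=\Psi_-^\circ\,\sB,\qquad\Psi_-^\circ=\sG_-\Psi_\circ ,
\end{equation}
where $\Psi_\circ$ is $1$ on an isolated point, and is the framing of
$(\cO(-1),\cO)$ on $\PP^1$. Put $\Psi_+^\circ=(\Psi_-^\circ(-\hbar)^*)^{-1}$. Both
$\Psi^\circ_\pm$ are holomorphic and invertible on $\HH_\pm$. The matrices
$\sA_\pm=\Psi_\pm(\Psi_\pm^\circ)^{-1}$ are block unitriangular, in opposite
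directions. Their poles lie in $\frac1n\Z$ for some $n$, and they are
$O(e^{C|\hbar|})$ outside fixed small discs about these points.

\smallskip\noindent\emph{Step 1: the local conditions are polynomial in $Q$.}
For $0\neq\hbar_0\in\frac1n\Z$, let $\Lambda$ be the lattice spanned by the columns
of $\Psi_\pm$ over the holomorphic germs at $\hbar_0$. It is stable under
$e^{2\pi\ri\sigma\hbar}$ when $\sigma$ is the Chern class of an equivariant line
bundle. Apply to this operator the function which equals $\log(x/x_0)$ near each of
its eigenvalues $x_0$ at $\hbar_0$. By Cauchy's formula, $\Lambda$ is stable under
$\sigma\hbar-\sigma^{\rm s}\hbar_0$. By linearity this holds for all
$\sigma\in H_Y$, and so
\begin{equation}\label{eq:lattice}
e^{-t\hbar}\Lambda=e^{-t^{\rm s}\hbar_0}\Lambda .
\end{equation}

There is a unique factorisation of $\sA_\pm$ as $\sN$ times a unitriangular matrix
holomorphic at $\hbar_0$, in which $\sN$ is unitriangular and $\sN-1$ is a
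polynomial in $(\hbar-\hbar_0)^{-1}$ without constant term. The lattice
\eqref{eq:lattice} is spanned by the columns of
\[
\sN_{\hbar_0}(Q)\coloneqq e^{-t^{\rm s}\hbar_0}\,\sN\,e^{t^{\rm s}\hbar_0},
\]
and it determines this matrix. The conjugation multiplies the $(F,F')$ block by
$\prod Q_i^{w_i|\hbar_0|}$, the product being over the chain joining $F$ and $F'$.
The left-hand side of \eqref{eq:lattice} is unchanged by
$t\mapsto t+2\pi\ri c_1(\cM_i)$. So the blocks with non-integral exponents vanish,
and $\sN_{\hbar_0}$ is polynomial in $Q$. The entries of $\sN$ are obtained from
those of $\sA_\pm$ by a bounded number of products and Cauchy integrals. On an
annulus of fixed size about $\hbar_0$ we therefore have
\begin{equation}\label{eq:Nsmall}
\sN_{\hbar_0}(Q)=1+O\big(e^{C|\hbar_0|}\,|Q|^{|\hbar_0|}\big),\qquad
|Q|=\max_i|Q_i|\leq1 .
\end{equation}

\smallskip\noindent\emph{Step 2: an analytic solution.}
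Consider the bundle of meromorphic covectors $f$ such that $f\sN_{\hbar_0}(Q)$ is
holomorphic at each $\hbar_0$, and $f$ is holomorphic elsewhere. For $Q=Q(t)$ it is
$\cV e^{t\hbar}$. Near infinity, give it the frames $\tL_\circ\sD_\pm^{-1}$ outside
the discs, and $\tL_\circ\sD_\pm^{-1}\sN_{\hbar_0}^{-1}$ on slightly larger discs.
For small $Q$ the transitions are exponentially close to $1$, by \eqref{eq:Nsmall}
and the estimates for $\sD_\pm$ and $\tL_\circ$. Lemma~\ref{lem:glue} gives a family
of bundles on $\PP^1$ which is holomorphic at $Q=0$. There it is trivialised by the
constant covectors.

We obtain a matrix $\tL(Q,\hbar)$, holomorphic for small $Q$ and equal to $1$ at
$Q=0$ and at $\hbar=0$, with two properties. Each $\tL\,\sN_{\hbar_0}$ is holomorphic
and invertible at $\hbar_0$. Outside the discs,
\[
M_\pm\coloneqq\tL\,\sD_\pm\tL_\circ^{-1}
\]
has an invertible asymptotic expansion $M(Q,z)$, uniformly in $Q$.

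\smallskip\noindent\emph{Step 3: comparison with Gromov--Witten theory.}
We use two results, stated as Theorems 64 and 62 in \cite{Iri25}. The first is due to
Givental, Brown and Fan--Lee. It says that the restriction to $F$ of a point of
$\cL_Y$, expanded at $z=0$, lies on the cone of $F$ twisted by the inverse Euler
class of the normal bundle. The second is quantum Riemann--Roch \cite{CG}, by which
this twisted cone is the image of the untwisted one under $\sD e^{-\kappa\hbar}$.

Pass to tangent spaces and use the divisor equation. We find a formal change of
variables $t=\tau+\sigma(Q)$, with $\sigma(0)=0$, such that
$L'\coloneqq L_Y(\tau)e^{t\hbar}=\tL_Y(Q(\tau))e^{\sigma\hbar}$ satisfies
\begin{equation}\label{eq:formal}
L'\,\sD\,\tL_\circ^{-1}\in\End(H_Y)[\![z]\!][\![Q]\!],\qquad Q=Q(t).
\end{equation}
By Lemma~\ref{lem:poles} and the stability of $\Lambda$ under
$\sigma\hbar-\sigma^{\rm s}\hbar_0$, the $Q$-coefficients of $L'\sN_{\hbar_0}$ are
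holomorphic at $\hbar_0$ when $\hbar_0>0$. This series equals $1$ at $Q=0$, so its
inverse has the same property. The lattices at $\pm\hbar_0$ are dual by
\eqref{eq:jumps}, and $L'$ is unitary. So the conclusion also holds for $\hbar_0<0$.

Thus each $Q$-coefficient of $L'\tL^{-1}$ is entire in $\hbar$. By \eqref{eq:formal}
and Step 2 it is bounded outside the discs, and hence everywhere. Evaluating at
$\hbar=0$ gives $L'=\tL$. Since $L'\one=\one+\sigma\hbar+O(\hbar^2)$, both $\sigma$
and $L_Y$ converge.

\smallskip\noindent\emph{Step 4: asymptotics of the flat sections.}
For an isolated fixed point put $u_p=(t+\kappa)_p$. If $F_0$ is a curve, write
$(t+\kappa)|_{F_0}=s_0+s_1[\mathrm{pt}]$ and take $0<\Im s_1<2\pi$. The flat section
of $\PP^1$ attached to $\cO(k)$ pairs with $\one$ to give the Bessel function
\[
(2\hbar/\pi)^{1/2}e^{-s_0\hbar}K_0\big(2e^{s_1/2-\pi\ri k}\hbar\big).
\]
For $k=0,-1$ and $\hbar\in\HH_-$, the argument of $K_0$ has phase in
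$(-3\pi/2,3\pi/2)$. Assign to $\cO(k)$ the coordinate $s_0+2(-1)^ke^{s_1/2}$. Then
$L_\circ\Psi_\circ e^{U\hbar}\sim R_\circ$ on $\HH_-$.

By Lemma~\ref{lem:BB}, there is a non-empty open set of $t$ for which $Q(t)$ is as
small as we wish and $u\in\fU(S^{\rm LR})$. By \eqref{eq:triang},
\begin{equation}\label{eq:three}
L_Y\Psi_-e^{U\hbar}=M_-\cdot\big(L_\circ\Psi_\circ e^{U\hbar}\big)
\cdot\big(e^{-U\hbar}\,\sB\,e^{U\hbar}\big).
\end{equation}
Classes on distinct fixed components are orthogonal for $\chi$. So $\sB^\dagger$ and
$\sB$ are the triangular Gauss factors of the Gram matrix of $S^{\rm LR}$. By
\eqref{eq:gauss}, with $h=\Im u/2\pi$, we have $\sB^h-1=O(e^{-c|\Im\hbar|})$ outside
the discs, for some $c>0$. The last factor in \eqref{eq:three} has entries
$e^{\Re(u_b-u_a)\hbar}\sB^h_{ab}$, and $\Re u_b>\Re u_a$ when $b$ lies above $a$.
This factor is therefore exponentially close to $1$ on $\HH_-$ outside the discs.

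So \eqref{eq:three} is asymptotic to $MR_\circ$ there. By unitarity,
$L_Y\Psi_+e^{U\hbar}$ is bounded at infinity on $\HH_+$ outside the discs. Both
matrices are holomorphic in the discs by Steps 1 and 2. The maximum principle shows
that $L_Y$ solves $\mathrm{RH}(S^{\rm LR},u)$.
\end{proof}

\section{The integral quantum McKay correspondence}\label{sec:A}
Write $u=((u_\rho)_\rho,v)$, where $\rho$ runs over the non-special representations
and $v=\mathrm{pr}(u)$. From now on $L_\cX(u)$, $R_\cX(u)$, $L_Y(v)$ and $R_Y(v)$
denote the meromorphic continuations given by Theorem~\ref{thm:asym}.

\begin{thm}\label{thm:A}
For $u$ outside a proper analytic subset of $\fU_{r+l+1}$, define
$\Phi\colon\C^r\oplus H_Y\to H_\cX$ by
\[
e^{-u_\rho\hbar}e_\rho\longmapsto L_\cX\Psi_\cX(\cO\otimes\rho),\qquad
L_Y\Psi_Y(\cE)\longmapsto L_\cX\Psi_\cX(\UU_K\cE),
\]
so that $\Phi|_{H_Y}=L_\cX\UU L_Y^{-1}$. Then $\Phi$ is holomorphic and invertible on
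$\HH_+$, and intertwines
$\bigoplus_\rho(d+\hbar\,du_\rho)\oplus\mathrm{pr}^*\nabla^Y$ with $\nabla^\cX$. It
maps $\Z[q^{\pm1}]^r\oplus K(Y)$ onto $K(\cX)$. It has an asymptotic expansion
$\Phi(z)=\Phi_0+\Phi_1z+\cdots$, which satisfies
\begin{equation}\label{eq:PhiR}
\Phi(-z)^*\Phi(z)=1,\qquad R_\cX=\Phi\,(1\oplus R_Y).
\end{equation}
\end{thm}
\begin{proof}
The map $\UU_K$ sends the basis $(\cM_i)$ onto the special part of the basis
$(\cO\otimes\rho)$. Hence $\Phi=R_{\cX,+}(1\oplus R_{Y,+})^{-1}$, and $\Phi$ takes
an integral flat frame to an integral flat frame. The other assertions follow from
Theorem~\ref{thm:asym} and Proposition~\ref{prop:RH}.
\end{proof}

To specialise to the crepant case we need the behaviour of $\UU$ at $\hbar=0$. Define
an operator on $H_\cX$ by
\[
\mu\,\one_g=\big(\age(g)-\tfrac12\operatorname{codim}V^g\big)\one_g .
\]
It is skew-adjoint, kills $\one_\cX$, and has its eigenvalues in $(-1,1)$. As
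$\hbar\to0$ in any sector,
\begin{equation}\label{eq:small}
\big(\hbar^{-\mu}\Psi_\cX(\cE)\big)_g=
\frac{\Gamma(1-f_1)\Gamma(1-f_2)+o(1)}{2\pi}\;
\hbar^{-\frac12\dim V^g}\,\ch_\hbar(\cE)_g .
\end{equation}

\begin{lem}\label{lem:U0}
As $\hbar\to0$ in any sector, $\hbar^{-\mu}\UU$ tends to the map $\UU_0$ given by
\[
\one_Y\mapsto\one_\cX,\qquad
c_1(\cM_i)\mapsto\frac1{2\pi\ri}\sum_{(g)}\Gamma(1-f_1)\Gamma(1-f_2)
\big(\chi_{\rho_i}(g^{-1})-\dim\rho_i\big)\one_g .
\]
\end{lem}
\begin{proof}
Apply the framings to $2\pi\hbar\,\cO$ and $\cM_i-(\dim\rho_i)\cO$. On $Y$ the
results tend to the basis $\one_Y$, $\ri c_1(\cM_i)$. On $\cX$ use \eqref{eq:small},
noting that $\chi_{\rho_i}(g^{-1})=\dim\rho_i$ whenever $V^g\neq0$.
\end{proof}

\begin{cor}\label{cor:SL}
Let $G<\SL(2;\C)$. Then $\UU$ is a symplectic isomorphism, holomorphic at
$z=\infty$, and $\Phi=\UU_0$. After analytic continuation $\UU(\cL_Y)=\cL_\cX$, and
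the two Frobenius manifolds are identified by an affine map with linear part
$\UU_0$.
\end{cor}
\begin{proof}
Here $r=0$ and $\mu=0$. The ages are integers and $c_1(T\cZ)=2$ on both sides, so
$\UU$ is a single-valued meromorphic function of $\hbar$. It is holomorphic at $0$
by Lemma~\ref{lem:U0}, and symplectic by \eqref{eq:pairing}. Since $\UU_K$ matches
the standard bases and their duals, $\UU_0L_Y\UU^{-1}$ solves the problem for $\cX$.
By uniqueness,
\begin{equation}\label{eq:crepant}
L_\cX^{-1}\UU_0=\UU\,L_Y^{-1}.
\end{equation}
This identifies the cones and the connections. Applying it to $\one_Y$ and taking
the coefficient of $\hbar$ gives
$\tau_\cX=\UU_0\tau_Y+\partial_\hbar\UU|_{\hbar=0}\one_Y$.
\end{proof}

\begin{rmk}
For $1\neq g\in\SL(2;\C)$ we have $\Gamma(1-f_1)\Gamma(1-f_2)=\pi/\sin\pi f_1$. By
orthogonality of characters, $\UU_0$ is then inverse to the linear map of
Bryan--Gholampour \cite{BGh}. For binary dihedral groups, Corollary~\ref{cor:SL} is
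\cite[Thm.~A]{BM}. The $K$-theory map used there is $\UU_K^{-1}$ composed with
$\rho\mapsto\rho^\vee$, which is induced by an automorphism of $\cX$. The framings
there omit the scalar $\hbar^{-2\hbar}$, which is common to both sides.
\end{rmk}

\section{The higher-genus correspondence}\label{sec:B}
In view of Proposition~\ref{prop:X} and \eqref{eq:PhiR}, it remains to identify the
calibration of $Y$.

\begin{prop}\label{prop:canonical}
The series $R_Y$ is the canonical calibration of $Y$.
\end{prop}
\begin{proof}
We work near the large radius limit, over the algebraic closure of the fraction
field of $\C[\![Q]\!]$. By Proposition~\ref{prop:Y}, the canonical calibration is
$MR_\circ e^{a}$, where $a=\sum_ka_kz^{2k-1}$ is constant and diagonal.

Suppose that $F_0=E_j$ is a curve. The substitution $Q_j^{1/2}\mapsto-Q_j^{1/2}$
exchanges the two idempotents attached to $F_0$. It fixes $RR_0^{-1}$ for
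$R=MR_\circ$. It does so for the canonical calibration too, by uniqueness, since the
cohomological field theory is defined over $\C[\![Q]\!]$. Thus in all cases $a$ is a
scalar on each $H^*(F)$, and it commutes with $R_\circ$. Formula \eqref{eq:GT}, for
$Y$ and for the fixed components, gives
\[
\cA_Y\propto\widehat M\,\widehat{e^{a}}\bigotimes_F\cA_F .
\]

Both sides are power series in $Q$. At $Q=0$, localisation and quantum Riemann--Roch
\cite{CG} give $\cA_Y\propto\widehat\sD\bigotimes_F\cA_F$. Since $M(0,z)=\sD$, the
operator $\widehat{e^a}$ fixes the degree-zero correlators of each $F$. By Mumford's
formula \cite{FP}, it inserts the Hodge class
$\exp\sum_kc_ka_k\ch_{2k-1}(\mathbb E)$, with non-zero constants $c_k$.

Suppose that $k$ is minimal with $a_k|_F\neq0$. According as $F$ is a point or
$\PP^1$, a one-point correlator then changes by a non-zero multiple of
\[
\int_{\overline M_{k,1}}\psi^{k-1}\ch_{2k-1}(\mathbb E)\qquad\text{or}\qquad
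\int_{\overline M_{k+1,1}}\psi\,\lambda_{k+1}\ch_{2k-1}(\mathbb E).
\]
These are non-zero multiples of
$\int_{\overline M_{k,1}}\psi^{k-1}\lambda_k\lambda_{k-1}$ and
$\int_{\overline M_{k+1}}\lambda_{k+1}\lambda_k\lambda_{k-1}$, which do not vanish
\cite{GP,FP}. Hence $a=0$.
\end{proof}

\begin{thm}\label{thm:B}
The ancestor correlators of $\cX$ and $Y$ converge in every genus, and continue
meromorphically to $\fU_{r+l+1}$ and $\fU_{l+1}$. For generic $u$,
\[
\cA_{\cX,u}\propto\widehat\Phi\,\big(\cA_{\rm pt}^{\otimes r}\otimes\cA_{Y,v}\big).
\]
If $G<\SL(2;\C)$, then $\mathsf Z_\cX\propto\widehat\UU\,\mathsf Z_Y$ under the same
continuation.
\end{thm}
\begin{proof}
By Propositions~\ref{prop:X} and~\ref{prop:canonical}, formula \eqref{eq:GT}
expresses each correlator as a rational function of finitely many coefficients of
$R_\cX$ or $R_Y$. This gives the first assertion. The second follows by quantising
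\eqref{eq:PhiR}. If $G<\SL(2;\C)$, it says that $\cA_\cX$ and $\cA_Y$ differ by the
linear substitution $\UU_0$. The last assertion then follows by quantising
\eqref{eq:crepant}.
\end{proof}

\section{The decoupling limit}\label{sec:C}

\subsection{The non-special representations}
We need a filtration of the complement of $D^b(Y)$ which is compatible with the
standard basis. Ishii--Ueda \cite{IU} constructed one for small cyclic groups. For
the other small groups they decomposed the complement of a different functor, and
expected the same for the McKay functor. Kawamata \cite{Kaw} allowed reflections. We
use the argument by which Dlab--Ringel \cite{DR} showed that algebras of global
dimension two are quasi-hereditary; see \cite{KW} for the case of orders.

\begin{prop}\label{prop:standard}
The non-special representations can be ordered as $\sigma_1,\dots,\sigma_r$ so that
there are $T$-equivariant torsion sheaves $\Delta_1,\dots,\Delta_r$ on $\cX$ with the
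following properties.
\begin{enumerate}
\item $\Delta_k$ is a quotient of $\cO\otimes\sigma_k$, and contains only the
representations $\sigma_1,\dots,\sigma_k$.
\item If a sheaf $\cE$ contains only these representations, then
$\mathrm{RHom}(\Delta_k,\cE)=\Hom_G(\sigma_k,\cE)$.
\item Either $\Delta_k$ has finite length and $\End\Delta_k=\C$, or it has pure
dimension one and $\End\Delta_k=\C[x]$, with $x$ injective of degree $w_k>0$. The
second case does not occur if $G$ contains no reflections.
\end{enumerate}
\end{prop}
\begin{proof}
Equivariant sheaves on $\cX$ are graded modules over $A=\C[V]\rtimes G$. Let $B$ be
the quotient of $A$ whose modules are those containing no special representation.

Each $M_\rho$ is reflexive, so it is the kernel of a map between free
$\C[V]^G$-modules. Hence $\Hom(\bigoplus M_{\rho_i},M_\rho)$ is a second syzygy over
$\End(\bigoplus M_{\rho_i})$. By Theorem~\ref{thm:wunram} it has projective
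dimension at most one. Using \eqref{eq:homs}, we obtain a complex
\begin{equation}\label{eq:resol}
0\to P''\to P'\to\cO\otimes\rho ,
\end{equation}
where $P'$ and $P''$ are sums of shifts of the $\cO\otimes\rho_i$, and which becomes
short exact on applying any $\Hom(\cO\otimes\rho_i,-)$.

Take $i=0$. It follows that, away from the origin, $P''\to P'$ is pulled back from
the inclusion of a subbundle on $V/G$. Its cokernel is locally free there and has
projective dimension at most one, so it is torsion-free. It maps generically
isomorphically to $\cO\otimes\rho$, and hence injectively. Thus \eqref{eq:resol} is
a resolution of a torsion sheaf, namely the projective $B$-module generated by
$\rho$. This sheaf has finite length if $G$ contains no reflections. The resolution
shows that
\begin{equation}\label{eq:ext}
\Ext_B^\bullet=\Ext_A^\bullet\quad\text{on $B$-modules}.
\end{equation}
So $B$ has global dimension at most two, and kernels of maps between projective
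$B$-modules are projective.

We claim that some indecomposable projective $\Delta$ is as in (3), and that for
every projective $P$ the evaluation map
\begin{equation}\label{eq:eval}
\Hom(\Delta,P)\otimes_{\End\Delta}\Delta\to P
\end{equation}
is injective, with source a sum of shifts of $\Delta$.

Suppose first that some non-zero projective has finite length. Choose an
indecomposable one, $\Delta$, of least Loewy length. A projective submodule of the
radical of a sum of shifts of $\Delta$ has smaller Loewy length, so it is zero.
Applied to the kernel of a non-zero homogeneous endomorphism, this gives
$\End\Delta=\C$. The kernel of \eqref{eq:eval} receives no non-zero map from
$\Delta$. It therefore lies in the radical, and vanishes.

Suppose now that no non-zero projective has finite length. Choose a homogeneous
invariant $f$ which vanishes on the support of $B$ only at the origin. The
$f$-torsion of a projective has finite length and is the kernel of a power of $f$, so
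it is zero. The finitely generated graded $B[f^{-1}]$-modules have finite length. The
previous argument gives a projective $\Delta'$ among them whose evaluation maps are
injective and whose non-zero homogeneous endomorphisms are invertible. So
$\End\Delta'=\C[x^{\pm1}]$, and we may assume that $x^k=f$ with $k>0$.

Write $\Delta'$ as a summand of $P[f^{-1}]$, with $P$ projective. The lattice
$P\cap\Delta'$ is the kernel of an endomorphism of $P$, so it is projective. Hence so
is
\[
\Delta=\bigcap_{0\leq j<k}x^{-j}(P\cap\Delta'),
\]
which is again a kernel. It is stable under $x$, so $\End\Delta=\C[x]$. Each
$\Hom(\Delta,P)$ is torsion-free, hence free, over $\C[x]$. The map \eqref{eq:eval}
is injective because it is so after inverting $f$. This proves the claim.

Let $\Delta_r=\Delta$, shifted so that its top is $\cO_0\otimes\sigma_r$. By the
claim, the ideal of $B$ generated by $\sigma_r$ is a sum of shifts of $\Delta_r$. The
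quotient by this ideal therefore satisfies \eqref{eq:ext} again, and we conclude by
induction.
\end{proof}

Let $d_k\in\{0,1\}$ be the dimension of $\Delta_k$. Put $S_k=\Delta_k$ if $d_k=0$,
and $S_k=\Delta_k/x\Delta_k=(1-q^{-w_k})\Delta_k$ if $d_k=1$. Then $S_k$ is
$\cO_0\otimes\sigma_k$ plus a combination of the $\cO_0\otimes\sigma_i$ with $i<k$.
Let $S^Y$ be any basis of $K^c(Y)$ equivalent to the standard one, and put
\[
S^\infty=(S_1,\dots,S_r,\UU_KS^Y).
\]
Its Gram matrix is block upper triangular. The diagonal blocks are $1$ or
$1-q^{w_k}$, followed by the Gram matrix of $S^Y$. The entries are Laurent
polynomials. So $(\lambda c,v)\in\fU(S^\infty)$ for all large $\lambda>0$, provided
that $v\in\fU(S^Y)$ and
\begin{equation}\label{eq:cone}
\Im c_1<\dots<\Im c_r<0 .
\end{equation}

If $S^Y$ is standard, Lemma~\ref{lem:flag} shows that $S^\infty$ is equivalent to the
standard basis of $K^c(\cX)$. Mutations of $S^Y$ are mutations of $S^\infty$, as we
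see by taking $\lambda$ large. So $S^\infty$ is always asymptotic. Its dual basis
consists of classes $P_1,\dots,P_r$ and the image under $\UU_K$ of the dual basis of
$S^Y$. Theorems~\ref{thm:A} and~\ref{thm:B} therefore hold on $\fU(S^\infty)$, with
the $P_k$ in place of the non-special $\cO\otimes\rho$.

We shall need that each $P_k$ has rank zero. By Serre duality, the torsion sheaves
$\Delta_i\otimes K_\cX^{-1}$ pair to zero with $\UU_KS^Y$. They pair with the $S_k$
by a triangular matrix with units on the diagonal. Hence they span the same submodule
as the $P_k$.

\subsection{The limit}
If $d_k=0$, put $g_{k,\pm}=1$. If $d_k=1$ and $w=w_k$, put
\[
g_{k,+}=w^{-1/2}e^{(w-w\log w)\hbar}\,\gamma(w;\hbar),\qquad
g_{k,-}(\hbar)=g_{k,+}(-\hbar)^{-1}.
\]
Their common expansion $g_k(z)$ is $1$ or
$\exp\sum_j\frac{B_{2j}}{2j(2j-1)}(z/w)^{2j-1}$. These are the $R$-matrices of a
point and of the affine line of weight $w$. We write $g_\pm$, $g$ and $c$ for the
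corresponding diagonal matrices.

\begin{thm}\label{thm:C}
Let $v\in\fU(S^Y)$ be a point at which the problem for $Y$ is solvable. For $c$
outside a proper analytic subset of the cone \eqref{eq:cone}, the continuation of
$R_\cX$ to $\fU(S^\infty)$ is regular at $(\lambda c,v)$ for all large $\lambda$. As
$\lambda\to+\infty$, coefficientwise in $z$,
\[
R_{\cX,0}^{-1}R_\cX=g\oplus R_{Y,0}^{-1}R_Y+O(\lambda^{-1}),\qquad
R_{\cX,0}^{-1}\one_\cX\longrightarrow0\oplus R_{Y,0}^{-1}\one_Y .
\]
\end{thm}
\begin{proof}
Let $\Psi_\pm$ and $\sC$ refer to $S^\infty$, and $\Psi^Y_\pm$ to $S^Y$. Put
\[
W_\pm=g_\pm\oplus L_Y\Psi^Y_\pm,\qquad
\sJ_\pm=\hbar^{-\mu}\Psi_\pm W_\pm^{-1},\qquad
\sT=\sJ_+^{-1}\sJ_-=W_+\sC^\dagger W_-^{-1},
\]
where the last product is continued from $\ri\R_{<0}$. None of these depends on
$\lambda$ or $c$.

\smallskip\noindent\emph{Step 1: $\sJ_\pm$ have invertible limits as $\hbar\to0$.}
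On $H_Y$ we have $\sJ_\pm=\hbar^{-\mu}\UU L_Y^{-1}$, which tends to $\UU_0$. Up to a
convergent scalar factor, the $k$-th column of $\sJ_-$ is
$\hbar^{d_k/2}\hbar^{-\mu}\Psi_\cX(\Delta_k)$. If $\dim V^g>d_k$, then
$\ch_\hbar(\Delta_k)_g$ vanishes at $\hbar=0$ to order at least $\dim V^g-d_k$. So
this column converges, by \eqref{eq:small}.

The matrix $\sT$ is block lower triangular, and its diagonal blocks are the identity
by \eqref{eq:refl} and \eqref{eq:jumps}. Write
$S_i=\sum_k\overline{\chi(S_i,S_k)}\,P_k+\UU_K\cE_i$. The other entries of $\sT$ are
\[
g_{k,+}\,\overline{\chi(S_i,S_k)}\,g_{i,-}^{-1}\qquad\text{and}\qquad
L_Y\Psi_Y(\cE_i)\,g_{i,-}^{-1}.
\]
The factors $g_{k,+}$ and $g_{k,-}^{-1}$ are asymptotic to constant multiples of
$\hbar^{-d_k/2}$. The first entry converges because $\chi(S_i,S_k)$ vanishes at
$q=1$ if $d_i=1$ or $d_k=1$. For the second, $\Psi_Y$ has a finite limit on classes
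of rank zero. The class $\cE_i$ has rank zero because the $P_k$ do, and if $d_i=1$ it
is $1-q^{-w_i}$ times a class of rank zero.

Thus $\sJ_-$, $\sT$ and $\sJ_+=\sJ_-\sT^{-1}$ converge in every sector. The limits
are invertible because $\sJ_-(-\hbar)^*e^{\pi\ri\mu}\sJ_+(\hbar)=1$.

\smallskip\noindent\emph{Step 2: rescaling.}
Put $\zeta=\lambda\hbar$ and
\[
\Theta_\pm=(e^{-c\zeta}\oplus1)\,\sJ_\pm(\zeta/\lambda)^{-1}\zeta^{-\mu},\qquad
\text{so that}\qquad\Theta_-(-\zeta)^*\Theta_+(\zeta)=1 .
\]
For any $L$, with $R_\pm=L\Psi_\pm e^{U\hbar}$, we have
\begin{equation}\label{eq:rescale}
(\lambda^\mu L\lambda^{-\mu})\,\Theta_\pm^{-1}
=\lambda^\mu R_\pm\,(g_\pm\oplus R_{Y,\pm})^{-1}.
\end{equation}
So $\mathrm{RH}(S^\infty,(\lambda c,v))$ is solvable exactly when the following
bundle is trivial. It consists of the holomorphic covectors on $|\zeta|<2$, and has
the frames $\Theta_\pm$ on $|\zeta|>1$.

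Near $\ri\R_{<0}$, the off-diagonal entries of $\Theta_+\Theta_-^{-1}$ are those of
$\sT(\zeta/\lambda)$, multiplied by $e^{(c_i-c_k)\zeta}$ with $i<k$ or by
$e^{c_i\zeta}$. In a narrow sector about this ray $\sT=O(e^{C|\hbar|})$. By
\eqref{eq:cone}, the entries decay exponentially in $\zeta$, uniformly for large
$\lambda$. By duality the same holds near $\ri\R_{>0}$. Step 1 and
Lemma~\ref{lem:glue} now show that the bundles form a continuous family up to
$\lambda=\infty$. The limit $\cV_c^\infty$ has the frames
$\Theta^\infty_\pm=(e^{-c\zeta}\oplus1)\sJ_\pm(0)^{-1}\zeta^{-\mu}$, and depends
holomorphically on $c$.

\smallskip\noindent\emph{Step 3: $\cV_c^\infty$ is trivial for generic $c$.}
A global section is an entire covector $f(\zeta)$ such that
$\varphi_\pm=f(\Theta_\pm^\infty)^{-1}$ is bounded at infinity. The pairing
$(f(-\zeta),f'(\zeta))$ identifies the dual bundle with the pull-back under
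$\zeta\mapsto-\zeta$. So the degree is zero, and the bundle is trivial unless some
non-zero section vanishes at $\zeta=0$. Suppose that this happens for all $c$. Over a
non-empty open set of $c$, such sections form a vector bundle $\mathcal K\neq0$.

Let $f$ be a local holomorphic section of $\mathcal K$. The components of
$\partial_{c_k}f$ are $\partial_{c_k}\varphi_\pm-\zeta\varphi_\pm e_{kk}$. So
$f'=\zeta^{-1}\partial_{c_k}f$ is a global section of $\cV^\infty_c$. The function
$(f(-\zeta),f'(\zeta))$ is entire and bounded. It vanishes at $0$ and tends to
$-\varphi_k(\infty)^2$ at infinity. Hence $\varphi_k(\infty)=0$, and
$\partial_{c_k}f$ is again a section of $\mathcal K$. Thus $\mathcal K$ is preserved
by the trivial connection, and has a non-zero section $f$ independent of $c$.

For this $f$, the component $\varphi_{\pm,k}$ is $e^{c_k\zeta}$ times a function
independent of $c$. It tends to $0$ as $\zeta\to0$, since the eigenvalues of $\mu$
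exceed $-1$. So it is bounded on $\HH_\pm$ for all $c$ in an open set. Varying
$\Im c_k$ shows that it decays exponentially at both ends of the imaginary axis. A
bounded holomorphic function on a half-plane with this property is zero.

Only the $H_Y$-components of $\varphi_\pm$ remain. They agree on both rays, because
the transitions are block unitriangular. They define a holomorphic function on
$\C^\times$ which is bounded at infinity and tends to $0$ at the origin. Hence $f=0$,
a contradiction.

\smallskip\noindent\emph{Step 4: conclusion.}
Fix $c$ with $\cV_c^\infty$ trivial. By Lemma~\ref{lem:glue} the problem is solvable
for large $\lambda$, and the coefficients of the expansion of \eqref{eq:rescale} in
$\zeta^{-1}=z/\lambda$ converge. Write
$R_\cX(g\oplus R_Y)^{-1}=\sum_k\Xi_kz^k$. Then each $\lambda^k\lambda^\mu\Xi_k$
converges, and the limit $\Xi^\infty$ for $k=0$ is invertible. So
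$\Xi_0^{-1}\Xi_k=O(\lambda^{-k})$, which gives the first assertion.

By Lemma~\ref{lem:U0}, $(\Theta_\pm^\infty)^{-1}\one_Y=\one_\cX$. The limiting
solution applied to $\one_\cX$ is therefore entire and bounded, so it is constant.
Its value at infinity gives $\Xi^\infty\one_Y=\one_\cX$. Since
$\lambda^\mu\one_\cX=\one_\cX$, we conclude that $\Xi_0^{-1}\one_\cX\to\one_Y$.
\end{proof}

\begin{rmk}
We may take $S^Y=S^{\rm LR}$, and $v$ in the domain of convergence of the series of
$Y$. The two limits in Theorem~\ref{thm:C} are exactly the data which enter
\eqref{eq:GT}. So they recover the ancestor invariants of $Y$ in every genus from the
calibration of $\cX$.
\end{rmk}

\appendix
\section{Gluing at an irregular singular point}\label{app}
The following is a form of the Malgrange--Sibuya theorem with parameters; compare
\cite{Mal}. Cover a neighbourhood of $\hbar=\infty$ by finitely many open sectors. We
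also allow a periodic family of small discs to be removed from the sectors, in which
case slightly larger discs are added to the cover.

\begin{lem}\label{lem:glue}
Let $\cV$ be a holomorphic vector bundle on $\C$, with frames $\Theta_\alpha$ over
the sets of such a cover. Assume that
$\Theta_\alpha\Theta_\beta^{-1}=1+O(e^{-c|\hbar|})$ uniformly, for some $c>0$.
\begin{enumerate}
\item The sections $f$ whose components $f\Theta_\alpha^{-1}$ are uniformly bounded
near infinity define an extension of $\cV$ to $\PP^1$. These components have an
asymptotic expansion in $z$, independent of $\alpha$. Its constant term identifies
the fibre at infinity with $\C^N$.
\item Let the data depend holomorphically, or continuously, on a parameter, with
locally uniform estimates. Then triviality of the extension is an open condition.
Where it holds, the global frame normalised at $\hbar=0$ and its asymptotic
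coefficients depend on the parameter in the same way. In a holomorphic family over a
connected base with one trivial member, they are meromorphic on the whole base.
\end{enumerate}
\end{lem}
\begin{proof}
Shrink the cover slightly, take a partition of unity $\varrho_\alpha$ with bounded
derivatives, and put $\Theta=\sum\varrho_\alpha\Theta_\alpha$. This is a smooth frame
near infinity, exponentially close to each $\Theta_\alpha$. By Cauchy's estimates
$\bar\partial\Theta=\omega\Theta$, where $\omega$ is smooth in $z$ and vanishes to
infinite order at $z=0$.

On a small disc in $z$, solve $\bar\partial M+M\omega=0$ by the Neumann series for
the Cauchy transform. The solution is invertible, and smooth by elliptic regularity.
Its Taylor series at $0$ contains no $\bar z$, since $\bar\partial M$ vanishes there
to infinite order. The frame $M\Theta$ is holomorphic, and we use it to extend $\cV$.
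Part (1) follows from the removable singularity theorem.

The construction preserves holomorphic or continuous dependence on parameters. The
extended bundle is described by one transition matrix on a circle. Part (2) is then
the usual statement about its Birkhoff factorisation, which is a linear Fredholm
problem.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} P.~Acosta and M.~Shoemaker, Quantum cohomology of toric blowups and
Landau--Ginzburg correspondences, arXiv:1504.04396.
\bibitem{BCR} A.~Brini, R.~Cavalieri and D.~Ross, Crepant resolutions and open
strings, \emph{J. Reine Angew. Math.} 755 (2019).
\bibitem{BM} A.~Brini and J.~Ma, Integral and higher-genus quantum McKay
correspondence in type D, arXiv:2610.22359.
\bibitem{BGh} J.~Bryan and A.~Gholampour, Root systems and the quantum cohomology of
ADE resolutions, \emph{Algebra Number Theory} 2 (2008).
\bibitem{BGr} J.~Bryan and T.~Graber, The crepant resolution conjecture, in
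\emph{Algebraic geometry---Seattle 2005}, Proc. Sympos. Pure Math. 80 (2009).
\bibitem{CLR} J.~Clingempeel, B.~Le Floch and M.~Romo, Brane transport in anomalous
$(2,2)$ models and localization, arXiv:1811.12385.
\bibitem{CCIT} T.~Coates, A.~Corti, H.~Iritani and H.-H.~Tseng, Computing genus-zero
twisted Gromov--Witten invariants, \emph{Duke Math. J.} 147 (2009).
\bibitem{CG} T.~Coates and A.~Givental, Quantum Riemann--Roch, Lefschetz and Serre,
\emph{Ann. of Math.} 165 (2007).
\bibitem{CI} T.~Coates and H.~Iritani, On the convergence of Gromov--Witten
potentials and Givental's formula, \emph{Michigan Math. J.} 64 (2015).
\bibitem{CIT} T.~Coates, H.~Iritani and H.-H.~Tseng, Wall-crossings in toric
Gromov--Witten theory I: crepant examples, \emph{Geom. Topol.} 13 (2009).
\bibitem{CV} G.~Cotti and A.~Varchenko, Equivariant quantum differential equation and
qKZ equations for a projective space: Stokes bases as exceptional collections, Stokes
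matrices as Gram matrices, and B-Theorem, in \emph{Integrability, quantization, and
geometry I}, Proc. Sympos. Pure Math. 103 (2021).
\bibitem{DR} V.~Dlab and C.~M.~Ringel, Quasi-hereditary algebras, \emph{Illinois J.
Math.} 33 (1989).
\bibitem{Dub} B.~Dubrovin, Painlev\'e transcendents in two-dimensional topological
field theory, in \emph{The Painlev\'e property}, Springer, 1999.
\bibitem{FP} C.~Faber and R.~Pandharipande, Hodge integrals and Gromov--Witten
theory, \emph{Invent. Math.} 139 (2000).
\bibitem{GGI} S.~Galkin, V.~Golyshev and H.~Iritani, Gamma classes and quantum
cohomology of Fano manifolds: Gamma conjectures, \emph{Duke Math. J.} 165 (2016).
\bibitem{GP} E.~Getzler and R.~Pandharipande, Virasoro constraints and the Chern
classes of the Hodge bundle, \emph{Nuclear Phys. B} 530 (1998).
\bibitem{Giv96} A.~Givental, Equivariant Gromov--Witten invariants, \emph{Internat.
Math. Res. Notices} (1996).
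\bibitem{Giv01} A.~Givental, Gromov--Witten invariants and quantization of quadratic
Hamiltonians, \emph{Mosc. Math. J.} 1 (2001).
\bibitem{Hu} X.~Hu, The quantum McKay correspondence for singularities of type D,
\emph{Adv. Math.} 240 (2013).
\bibitem{Iri09} H.~Iritani, An integral structure in quantum cohomology and mirror
symmetry for toric orbifolds, \emph{Adv. Math.} 222 (2009).
\bibitem{Iri17} H.~Iritani, Shift operators and toric mirror theorem, \emph{Geom.
Topol.} 21 (2017).
\bibitem{Iri20} H.~Iritani, Global mirrors and discrepant transformations for toric
Deligne--Mumford stacks, \emph{SIGMA} 16 (2020), 032.
\bibitem{Iri25} H.~Iritani, Fourier analysis of equivariant quantum cohomology,
arXiv:2501.18849.
\bibitem{IU} A.~Ishii and K.~Ueda, The special McKay correspondence and exceptional
collections, \emph{Tohoku Math. J.} 67 (2015).
\bibitem{JK} T.~Jarvis and T.~Kimura, Orbifold quantum cohomology of the classifying
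space of a finite group, \emph{Contemp. Math.} 310 (2002).
\bibitem{Kaw} Y.~Kawamata, Derived categories of toric varieties III, \emph{Eur. J.
Math.} 2 (2016).
\bibitem{KW} S.~K\"onig and A.~Wiedemann, Global dimension two orders are
quasi-hereditary, \emph{Manuscripta Math.} 66 (1990).
\bibitem{LP} Q.~Li and F.~Perroni, Equivariant cohomological crepant resolution
conjecture for ADE-orbifolds, arXiv:2609.17494.
\bibitem{Mal} B.~Malgrange, Sur les d\'eformations isomonodromiques I, II, in
\emph{Math\'ematique et physique}, Progr. Math. 37 (1983).
\bibitem{Ruan} Y.~Ruan, The cohomology ring of crepant resolutions of orbifolds,
\emph{Contemp. Math.} 403 (2006).
\bibitem{Tel} C.~Teleman, The structure of 2D semi-simple field theories,
\emph{Invent. Math.} 188 (2012).
\bibitem{Tse} H.-H.~Tseng, Orbifold quantum Riemann--Roch, Lefschetz and Serre,
\emph{Geom. Topol.} 14 (2010).
\bibitem{VdB} M.~Van den Bergh, Three-dimensional flops and noncommutative rings,
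\emph{Duke Math. J.} 122 (2004).
\bibitem{Wem} M.~Wemyss, The $\GL(2,\C)$ McKay correspondence, \emph{Math. Ann.} 350
(2011).
\bibitem{Wun} J.~Wunram, Reflexive modules on quotient surface singularities,
\emph{Math. Ann.} 279 (1988).
\end{thebibliography}

\end{document}
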